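\documentclass[12pt,reqno,a4paper]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{lemma*}{Lemma}

\let\epsilon\varepsilon
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\adj}{adj}

\title{On the maximum density of $r$-graphs in which every $r+1$ vertices span zero or two edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Frankl and F\"uredi asked how dense an $r$-uniform hypergraph can be if every $r+1$
  vertices span either zero or two edges. Their construction has density $2^{1-r}$, and
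  the known upper bound is $1/r$. We prove that the maximum density is $r^{-1+o(1)}$. As
  a byproduct, we determine the exponents for $r$-uniform hypergraphs of girth five and
  for $q$-ary codes of distance five, for all $r$ and $q$.
\end{abstract}

\section{Introduction}

An \emph{$r$-graph} $H$ is a family of $r$-subsets, called edges, of a finite vertex
set. We write $e(H)$ for its number of edges. We call $H$ \emph{closed} if every set of
$r+1$ vertices spans either no edge or exactly two edges. Complete bipartite graphs are
closed $2$-graphs, and further examples come from tournaments. Let $W_4$ and $L_4$ be the
two tournaments of size $4$ with exactly one cyclic triangle. The cyclic triangles of a
tournament form a closed $3$-graph precisely when the tournament is locally transitive,
that is, when it contains neither $W_4$ nor $L_4$. The copies of $W_4$ and $L_4$ in any
tournament form a closed $4$-graph.

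Let $m(n,r)$ be the maximum number of edges of a closed $r$-graph on $n$ vertices. Induced
subgraphs of closed $r$-graphs are closed, so $m(n,r)/\binom nr$ is non-increasing in $n$,
and we may define
\begin{align*}
  f(r) & = \lim_{n\to\infty} m(n,r)\Big/\binom nr.
\end{align*}

In 1984, Frankl and F\"uredi~\cite{FF} classified the closed $3$-graphs, which gives
$f(3)=5/18$, and raised the problem of determining $m(n,r)$ for larger $r$. They observed
that the simplices containing the origin, in a generic point set in $\mathbb{R}^{r-1}$,
form a closed $r$-graph. This gives $f(r)\geq 2^{1-r}$. Baber (see~\cite{GS}) used random
tournaments to show that $f(4)=1/4$, and Gunderson and Semeraro~\cite{GS} determined
$m(n,4)$ for infinitely many $n$. The general upper bound $f(r)\leq 1/r$ comes from an
argument of de~Caen~\cite{dC} (see also~\cite{GS}). We know of no earlier lower bound on
$f(r)$ that is not exponentially small.

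Much more is known about the relaxed problem in which $r+1$ vertices may span \emph{at
most} two edges, that is, about the Tur\'an density of the $r$-graph $H_3^r$ with $r+1$
vertices and three edges. Sidorenko~\cite{Sid} proved that $\pi(H_3^r)\geq r^{-2}$, and
Clemen~\cite{Cle} gained a factor of order $\sqrt{\log r}$. Recently, Yang and
Zhu~\cite{YZ} showed that $\pi(H_3^r)=r^{-1+o(1)}$, and Pikhurko, Yang and Zhu~\cite{PYZ}
showed that $\pi(H_3^r)=\Theta(1/r)$. These bounds do not transfer to $f(r)$. In a closed
$r$-graph, \emph{every} vertex outside an edge must be exchangeable with a vertex of that
edge, so one cannot even delete a single unwanted edge.

We prove that the upper bound nevertheless has the correct exponent.

\begin{theorem}\label{thm:main}
  We have $f(r)=r^{-1+o(1)}$. More precisely, for every $\epsilon>0$ there exists $r_0$
  such that for all $n\geq r\geq r_0$ we have
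  \begin{align*}
    r^{-1-\epsilon}\binom nr & \leq m(n,r) \leq \frac{n}{r(n-r+1)}\binom nr.
  \end{align*}
\end{theorem}

Our argument has parallels with the work of Coregliano, Parente and Sato~\cite{CPS} on densities of
subtournaments. They prove upper bounds by sums of squares. From the equality conditions
they extract two properties of extremal objects, balance and the absence of certain small
configurations, and they identify these objects as carousels or as recursive blow-ups. In
our setting one square suffices, and its two equality conditions are closedness and
balance (Proposition~\ref{prop:square}). Our lower bound uses a recursive blow-up in
which a typical vertex of an edge can move freely within a set of relative size about
$1/r$. We build such an object as a union of many closed pieces, each described by a
decomposition tree similar to those of~\cite{CPS}.

The main difficulty is to keep the pieces apart. For this we construct Sidon-type sets
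that avoid many four-term equations at once (Lemma~\ref{lem:parabola}). The same sets
answer two further questions. Recall that a hypergraph has \emph{girth at least five} if
it has no Berge cycle of length $2$, $3$ or $4$. Let $A_q(n,5)$ be the maximum size of a
code of length $n$ and minimum distance at least $5$ over an alphabet of size $q$.

\begin{theorem}\label{thm:byproduct}
  Fix $r\geq 2$ and $q\geq 2$, and let $n\to\infty$.
  \begin{enumerate}[label=(\alph*)]
  \item The maximum number of edges of an $n$-vertex $r$-graph of girth at least five is
    $n^{3/2-o(1)}$.
  \item We have $A_q(n,5)=q^n\,n^{-2-o(1)}$.
  \end{enumerate}
\end{theorem}

The earlier results known to us are the following. Part~(a) was proved for $r=3$, in a
sharp form, by Lazebnik and Verstra\"ete~\cite{LV}, and for $r\in\{4,5,6\}$ by Haymaker,
Tait and Timmons~\cite{HTT}, who explain the obstacle for larger $r$. Part~(b) is known
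for $q\leq 4$, while for larger alphabets Dumer~\cite{Dum} obtained the exponent $7/3$ in
place of $2$.

We stress that Theorem~\ref{thm:main} determines only the exponent. Whether
$f(r)=\Theta(1/r)$ remains open.

\medskip

Section~\ref{sec:LB} contains the construction behind Theorem~\ref{thm:main}, and
Section~\ref{sec:UB} contains the upper bound and its equality conditions. We deduce
Theorem~\ref{thm:byproduct} in Section~\ref{sec:byproduct}. The proofs of two arithmetic
lemmas are deferred to Sections~\ref{sec:words} and~\ref{sec:parabola}.

\section{Lower bounds}\label{sec:LB}

Throughout, $[t]=\{1,\ldots,t\}$, and we write $Y+x$ and $Y-y$ for $Y\cup\{x\}$ and
$Y\setminus\{y\}$.

\subsection{Blow-ups and closed pieces}

It is enough to construct one finite example for each $r$.

\begin{lemma}\label{lem:blowup}
  If $H$ is a closed $r$-graph on $v$ vertices, then $f(r)\geq r!\,e(H)/v^r$.
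\end{lemma}

\begin{proof}
  Replace each vertex by a class of $t$ vertices, and each edge by the $t^r$ transversals
  of its classes. Let $X$ be a set of $r+1$ vertices of this blow-up. If $X$ meets $r+1$
  classes, then it spans zero or two edges because $H$ is closed. If $X$ meets exactly $r$
  classes, then it contains two transversals of them, and both or neither are edges.
  Otherwise $X$ spans no edge. So the blow-up is closed, and we let $t\to\infty$.
\end{proof}

\begin{remark}
  A simple example shows the mechanism. Take a prime $p\in[r^2,2r^2]$. Following Graham
  and Sloane~\cite{GrSl}, classify the $(r-1)$-subsets of $\mathbb{F}_p$ by their sum and
  their sum of squares, and take the largest class. No two of its members lie in a common
  $(r+1)$-set. Hence the $r$-sets containing a member form a closed $r$-graph, which has
  at least $r\binom pr/p^2$ edges. Lemma~\ref{lem:blowup} gives $f(r)=\Omega(r^{-3})$.

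  Here about $r^2$ classes are needed to separate the vertices of a typical $r$-set, and
  each checksum costs a factor equal to the number of classes. Below we use only slightly
  more than $r$ blocks, and subdivide them recursively where they are crowded.
\end{remark}

Our pieces come from the next lemma. Suppose that a finite set is partitioned into parts,
and that each part has a \emph{quota} equal to $1$ or $2$, the quotas adding up to $r$. A
\emph{selection} is an $r$-set that meets each part in exactly its quota of vertices.

\begin{lemma}\label{lem:piece}
  There is a closed $r$-graph whose edges are selections and which contains at least half
  of all selections.
\end{lemma}

\begin{proof}
  Let $C_1,\ldots,C_t$ be the parts with quota $2$ (possibly $t=0$). Choose a function
  $g\colon C_1\times\cdots\times C_t\to\mathbb{F}_2$ uniformly at random. For a selection
  $E$, put
  \begin{align*}
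    \hat g(E) & = \sum_{z\in(E\cap C_1)\times\cdots\times(E\cap C_t)} g(z).
  \end{align*}
  Each $\hat g(E)$ is uniformly distributed. So we can fix $g$ such that
  $H=\{E:\hat g(E)=1\}$ contains at least half of the selections.

  Let $E\in H$ and $x\notin E$, let $X=E+x$, and let $C$ be the part containing $x$. The
  selections inside $X$ are the sets $X-y$ with $y\in X\cap C$. If $C$ has quota $1$, there
  are two of them, and $\hat g$ takes the same value on both. If $C$ has quota $2$, there
  are three of them. Every term $g(z)$ that occurs in one of the three sums occurs in
  exactly two, so the three values add up to $0$. Since $\hat g(E)=1$, exactly two values
  equal $1$. In both cases $X$ spans exactly two edges.
\end{proof}

\subsection{Recursive decompositions}

Fix positive integers $N$ and $h$, and let $\Omega=[N]\times\{0,1\}^h$. For $i\in[N]$ and
a binary string $u$ of length at most $h$, the \emph{cell} $\Omega_{i,u}$ is the set of
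points $(i,x)$ such that $x$ starts with $u$. The cell $\Omega_i=\{i\}\times\{0,1\}^h$ is
called the $i$th \emph{block}.

We subdivide a cell as long as it contains at least three points of a given set, and we
record the subdivision in a word over the alphabet $\{0,1,\ldots,h\}$.

\begin{definition}\label{def:dec}
  Let $P$ be a non-empty subset of a cell $C\subset\Omega_i$. We define a family of cells
  $\cL(P,C)$ and a word $\omega(P)$ by induction on $|P|$.
  \begin{itemize}
  \item If $|P|\leq 2$, then $\cL(P,C)=\{C\}$. The word $\omega(P)$ is empty if $|P|=1$,
    and is the single letter $h$ if $|P|=2$.
  \item If $|P|\geq 3$, let $u$ be the longest common prefix of the strings of the points
    of $P$, let $d<h$ be its length, and let $P_j=P\cap\Omega_{i,uj}$ for $j=0,1$. Both
    sets are non-empty. We put
    \begin{align*}
      \cL(P,C) & = \cL(P_0,\Omega_{i,u0})\cup\cL(P_1,\Omega_{i,u1}); &
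      \omega(P) & = \omega(P_0)\,d\,\omega(P_1).
    \end{align*}
  \end{itemize}

  Now let $Y\subset\Omega$. The \emph{leaves} of $Y$ are the members of the families
  $\cL(Y\cap\Omega_i,\Omega_i)$, over all blocks that meet $Y$. The \emph{profile} of $Y$
  is the set of pairs $(C,|Y\cap C|)$, where $C$ is a leaf. The \emph{$i$th word} of $Y$
  is $w_i(Y)=h\,\omega(Y\cap\Omega_i)$ if $Y$ meets $\Omega_i$, and is empty otherwise.
\end{definition}

The leaves are pairwise disjoint and cover $Y$, and each contains one or two points of
$Y$. The word $w_i(Y)$ has length $|Y\cap\Omega_i|$.

\begin{lemma}\label{lem:dec}
  Let $Y,Y'\subset\Omega$.
  \begin{enumerate}[label=(\roman*)]
  \item\label{it:box} If $|Y'|=|Y|$ and $|Y'\cap C|=|Y\cap C|$ for every leaf $C$ of $Y$,
    then $Y$ and $Y'$ have the same profile and the same words.
  \item\label{it:delete} If $y\in Y\cap\Omega_i$, then $w_i(Y-y)$ is obtained from
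    $w_i(Y)$ by deleting one letter.
  \item\label{it:recover} If $w_i(Y)=w_i(Y')$ for every $i$, and $|Y\setminus Y'|\leq 2$,
    then $Y$ and $Y'$ have the same profile.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Each statement can be checked block by block. We prove it for non-empty subsets $P,P'$
  of a common cell $C$, by induction on $|P|$, with the notation of
  Definition~\ref{def:dec}.

  For~\ref{it:box}, the case $|P|\leq2$ is immediate. If $|P|\geq3$, then $P'$ lies in
  $\Omega_{i,u0}\cup\Omega_{i,u1}$ and has $|P_j|\geq1$ points in $\Omega_{i,uj}$. So $u$
  is also the longest common prefix for $P'$, and we apply induction in these two cells.

  For~\ref{it:delete}, the case $|Y\cap\Omega_i|=1$ is trivial. We show that if $|P|\geq2$
  and $y\in P$, then $\omega(P-y)$ arises from $\omega(P)$ by deleting a letter. This is
  clear for $|P|=2$. If $|P|=3$, then $\omega(P)$ is $h\,d$ or $d\,h$, while
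  $\omega(P-y)=h$. Let $|P|\geq4$ and, by symmetry, $y\in P_0$. If $|P_0|=1$, then
  $\omega(P)=d\,\omega(P_1)$ and $P-y=P_1$. If $|P_0|\geq2$, then
  $\omega(P-y)=\omega(P_0-y)\,d\,\omega(P_1)$, and induction applies.

  For~\ref{it:recover}, suppose that $\omega(P)=\omega(P')$ and $|P\setminus P'|\leq2$.
  Then $|P|=|P'|$, and the case $|P|\leq2$ is immediate. Let $|P|\geq3$. All letters of
  $\omega(P_0)$ and $\omega(P_1)$ exceed $d$, so the word $\omega(P)$ determines $d$,
  $\omega(P_0)$ and $\omega(P_1)$. Since $|P|\geq3$, the sets $P$ and $P'$ have a common
  point. Both longest common prefixes consist of the first $d$ bits of this point, so they
  coincide. Hence $P_j$ and $P'_j$ lie in the same cell $\Omega_{i,uj}$, with
  $\omega(P_j)=\omega(P'_j)$ and $|P_j\setminus P'_j|\leq2$, and induction applies.
\end{proof}

Item~\ref{it:recover} is the reason for allowing two points in a leaf: after two
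deletions, every subdivided cell still contains a point.

\subsection{Separating the profiles}

We now colour sets by checksums of their words. For a finite set $\cD$ of positive
integers, a \emph{$\cD$-square} is a number $Dt^2$, where $D\in\cD$ and $t$ is a positive
integer.

The first lemma encodes short words by integers, so that every insertion of a letter adds
a $\cD$-square. It is essential that $\cD$ does not depend on the size of the alphabet.
The proof is in Section~\ref{sec:words}.

\begin{lemma}\label{lem:words}
  For every $k\geq1$ there exist a finite set $\cD$ of positive integers and a positive
  integer $C$ such that the following holds for every $h\geq2$. There is a map $\varphi$
  from the words of length at most $k$ over $\{0,\ldots,h\}$ to $\{0,\ldots,h^C\}$ with
  these properties.
  \begin{enumerate}[label=(\roman*)]
  \item If $w'$ is obtained from $w$ by inserting one letter, then
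    $\varphi(w')-\varphi(w)$ is a $\cD$-square.
  \item If $w'\neq w''$ are both obtained from $w$ by inserting one letter, then
    $\varphi(w')\neq\varphi(w'')$.
  \end{enumerate}
\end{lemma}

The second lemma recovers two such increments, together with their positions, from their
sum and two checksums. The proof is in Section~\ref{sec:parabola}.

\begin{lemma}\label{lem:parabola}
  For every finite set $\cD$ of positive integers and every $\eta>0$ there exists $C$ such
  that the following holds for all positive integers $N$ and $M$. There are a finite field
  $F$ of characteristic greater than $2M$, with $|F|\leq CM^CN^{1+\eta}$, and a set
  $B\subset F$ of size $N$ with this property. Suppose that $c_1,\ldots,c_4$ are integers,
  that each $|c_j|$ is zero or a $\cD$-square not exceeding $M$, and that
  $b_1,\ldots,b_4\in B$. If
  \begin{align*}
    \sum_jc_j=0\ \text{ in }\mathbb{Z}\qquad\text{and}\qquad
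    \sum_jc_jb_j=\sum_jc_jb_j^2=0\ \text{ in }F,
  \end{align*}
  then $\sum_{j:\,b_j=b}c_j=0$ for every $b\in B$.
\end{lemma}

Call a set $Y\subset\Omega$ \emph{$k$-sparse} if it has at most $k$ points in each block.

\begin{lemma}\label{lem:colouring}
  For every $k\geq1$ there exists $C$ such that the following holds for all $r\geq3$,
  $N\geq1$ and $h\geq2$. The $k$-sparse $(r-1)$-subsets of $\Omega$ can be coloured with
  at most $h^CN^{2+2/k}$ colours so that
  \begin{enumerate}[label=(\roman*)]
  \item sets with the same profile have the same colour;
  \item if $Y$ and $Y'$ have the same colour and $|Y\setminus Y'|\leq2$, then they have
    the same profile.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Take $\cD$ and $\varphi$ from Lemma~\ref{lem:words}, and let $M$ be the upper bound on
  $\varphi$ given there. Take $F$ and $B=\{\beta_1,\ldots,\beta_N\}$ from
  Lemma~\ref{lem:parabola} with $\eta=1/k$. Let $W\leq(h+2)^k$ be the number of words of
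  length at most $k$, and let $\iota$ be a bijection from these words to
  $\mathbb{Z}/W\mathbb{Z}$. Writing $w_i=w_i(Y)$, we give $Y$ the colour
  \begin{align*}
    \Big(\sum_i\varphi(w_i)\bmod 2M,\ \ \sum_i\varphi(w_i)\beta_i,\ \
    \sum_i\varphi(w_i)\beta_i^2,\ \ \sum_i\iota(w_i)\Big).
  \end{align*}
  The number of colours is at most $2MW|F|^2\leq h^CN^{2+2/k}$ for a suitable $C=C(k)$.
  Item~(i) follows from Lemma~\ref{lem:dec}\ref{it:box}.

  For~(ii), choose $S\subset Y\cap Y'$ of size $r-3$. Write $Y=S+y_1+y_2$ and
  $Y'=S+y_3+y_4$, and let $y_j$ lie in block $i_j$. Let $\Delta_1$ and $\Delta_2$ be the
  increments of $\sum_i\varphi(w_i)$ when we add $y_1$ and then $y_2$ to $S$. Define
  $\Delta_3$ and $\Delta_4$ in the same way from $y_3$ and $y_4$. By
  Lemma~\ref{lem:dec}\ref{it:delete}, adding $y_j$ inserts one letter into the $i_j$th
  word and changes no other word. Hence each $\Delta_j$ is a $\cD$-square in $[M]$.

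  The first coordinate of the colour gives $\Delta_1+\Delta_2=\Delta_3+\Delta_4$, since
  both sides lie in $[2M]$. The second and third coordinates give the other hypotheses of
  Lemma~\ref{lem:parabola}, with
  $(c_1,\ldots,c_4)=(\Delta_1,\Delta_2,-\Delta_3,-\Delta_4)$ and $b_j=\beta_{i_j}$. It
  follows that $\varphi(w_i(Y))=\varphi(w_i(Y'))$ for every $i$. As all $\Delta_j$ are
  positive, it also follows that $\{i_1,i_2\}=\{i_3,i_4\}$. For $i$ outside this set we
  have $w_i(Y)=w_i(S)=w_i(Y')$.

  If $i_1\neq i_2$, then for $i\in\{i_1,i_2\}$ both $w_i(Y)$ and $w_i(Y')$ are obtained
  from $w_i(S)$ by inserting one letter. They are therefore equal by
  Lemma~\ref{lem:words}(ii). If $i_1=i_2$, then only the $i_1$th words can differ, and the
  last coordinate of the colour shows that they do not.

  So $Y$ and $Y'$ have the same words, and Lemma~\ref{lem:dec}\ref{it:recover} completes
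  the proof.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
  Fix $k$ such that $(2+2/k)(1+1/k)<2+\epsilon$. For $r\geq3$, let
  \begin{align*}
    N & = \lceil 2r^{1+1/k}\rceil, & h & = \lceil\log_2r\rceil, & v & = |\Omega|\geq2r^2.
  \end{align*}

  Choose $r-1$ points of $\Omega$ independently and uniformly at random. Two of them
  coincide with probability at most $r^2/(2v)\leq1/4$. Some block receives more than $k$
  of them with probability at most $\binom r{k+1}N^{-k}\leq2^{-k}/(k+1)!\leq1/4$. Hence
  there are at least $v^{r-1}/(2(r-1)!)$ sets of size $r-1$ that are $k$-sparse.

  Let $K\leq h^CN^{2+2/k}$ be the number of colours in Lemma~\ref{lem:colouring}, and let
  $\mathcal{Y}$ be a largest colour class. Then
  \begin{align}\label{eq:class}
    |\mathcal{Y}| & \geq\frac{v^{r-1}}{2K(r-1)!}.
  \end{align}

  Let $\tau$ be the profile of a member of $\mathcal{Y}$, and let $U_\tau$ be the set of
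  points of $\Omega$ that lie in no leaf of $\tau$. The leaves meet at most $r-1\leq N/2$
  blocks, so $|U_\tau|\geq v/2$. Partition $\Omega$ into the leaves and $U_\tau$. Give each
  leaf the quota recorded in $\tau$, and give $U_\tau$ the quota $1$. By
  Lemma~\ref{lem:dec}\ref{it:box}, the selections are exactly the sets $Y+x$ where $Y$ has
  profile $\tau$ and $x\in U_\tau$. All these sets $Y$ belong to $\mathcal{Y}$. Let
  $H_\tau$ be the closed $r$-graph on $\Omega$ given by Lemma~\ref{lem:piece}, and let $H$
  be the union of the $H_\tau$ over all profiles of members of $\mathcal{Y}$.

  Suppose that an $(r+1)$-set $X$ contains an edge of $H_\tau$ and an edge of $H_{\tau'}$.
  Then $X$ contains sets $Y,Y'\in\mathcal{Y}$ with profiles $\tau$ and $\tau'$. Since
  $|Y\setminus Y'|\leq|X\setminus Y'|=2$, Lemma~\ref{lem:colouring}(ii) gives $\tau=\tau'$.
  Thus the pieces $H_\tau$ are edge-disjoint, and all edges inside an $(r+1)$-set belong
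  to a single piece. In particular, $H$ is closed.

  We have $e(H)\geq\frac12\cdot\frac v2\cdot|\mathcal{Y}|$. By~\eqref{eq:class} and
  Lemma~\ref{lem:blowup},
  \begin{align*}
    f(r) & \geq\frac{r!\,e(H)}{v^r}\geq\frac{r}{8K}\geq\frac{r}{8h^CN^{2+2/k}}.
  \end{align*}
  By the choice of $k$, the right-hand side is at least $r^{-1-\epsilon}$ for large $r$.
  Finally, $m(n,r)\geq f(r)\binom nr$ for every $n\geq r$ by monotonicity.
\end{proof}

\section{Upper bounds}\label{sec:UB}

The upper bound is due to de~Caen~\cite{dC}; see also~\cite{GS}. We state it as an
identity, so that its equality conditions can be read off as in~\cite{CPS}.

\begin{proposition}\label{prop:square}
  Let $H$ be an $r$-graph with $n\geq r$ vertices and $e$ edges, in which every $r+1$
  vertices span at most two edges. Let $s$ be the number of $(r+1)$-sets that span exactly
  one edge. For an $(r-1)$-set $S$, let $d(S)$ be the number of edges containing $S$, and
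  let $\bar d=re/\binom n{r-1}$ be the average of these numbers. Then
  \begin{align*}
    e\,(n-r\bar d) & = s+\sum_S\big(d(S)-\bar d\,\big)^2.
  \end{align*}
\end{proposition}

\begin{proof}
  For an edge $E$, the sum $\sum_{y\in E}d(E-y)$ equals $r$ plus the number of $x\notin E$
  such that $E+x$ spans two edges. Summing over all edges gives $\sum_Sd(S)^2=ne-s$. It
  remains to subtract $\sum_S\bar d^{\,2}=re\bar d$.
\end{proof}

The right-hand side is non-negative, so $\bar d\leq n/r$. Equivalently,
\begin{align*}
  e & \leq\frac{n}{r^2}\binom n{r-1}=\frac{n}{r(n-r+1)}\binom nr,
\end{align*}
which completes the proof of Theorem~\ref{thm:main}. Equality requires both terms to
vanish: $H$ must be closed, and it must be balanced, with $d(S)=n/r$ for every $S$. The
construction of Section~\ref{sec:LB} meets the first condition exactly, and it misses the
bound by a factor $r^{o(1)}$.

\section{Proof of Theorem~\ref{thm:byproduct}}\label{sec:byproduct}

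In both parts we fix $\eta>0$ and apply Lemma~\ref{lem:parabola} with a constant $M$ and
$\cD=[M]$. All integer coefficients of absolute value at most $M$ are then allowed, and
$|F|=O(N^{1+\eta})$. Write $\pi(b)=(b,b^2)\in F^2$.

\begin{proof}[Proof of part~(a)]
  For the upper bound, choose one pair from each edge. The chosen pairs are distinct and
  form a graph with no $4$-cycle, so there are $O(n^{3/2})$ of them.

  For the lower bound we use the standard passage from Sidon-type sets to hypergraphs
  (see~\cite{LV,HTT}). Let $M=2^r$. On the vertex set $F^2\times[r]$, take the edges
  \begin{align*}
    E(x,b) & = \{(x+2^i\pi(b),\,i):i\in[r]\}\qquad(x\in F^2,\ b\in B).
  \end{align*}
  Since the characteristic exceeds $2M$, any two vertices of an edge determine $x$ and
  $b$. So there are $|F|^2N\geq N^3$ edges on $r|F|^2=O(N^{2+2\eta})$ vertices.

  Suppose that there is a Berge cycle of length $\ell\in\{2,3,4\}$. It consists of
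  distinct vertices $v_j$ and distinct edges $E(x_j,b_j)\ni v_j,v_{j+1}$, with indices
  modulo $\ell$. Let $i_j\in[r]$ be the last coordinate of $v_j$. The integers
  $c_j=2^{i_{j+1}}-2^{i_j}$ are non-zero, they add up to zero, and $\sum_jc_j\pi(b_j)=0$.
  Consecutive edges are distinct and share a vertex, so $b_j\neq b_{j+1}$. By
  Lemma~\ref{lem:parabola}, this forces $\ell=4$, $b_1=b_3$ and $c_1+c_3=0$. Then
  $2^{i_2}+2^{i_4}=2^{i_1}+2^{i_3}$, so $i_2\in\{i_1,i_3\}$, a contradiction.

  Given $n$, we take $N$ of order $n^{1/(2+2\eta)}$ and add isolated vertices. Since $\eta$
  is arbitrary, the result follows.
\end{proof}

\begin{proof}[Proof of part~(b)]
  The sphere-packing bound gives $A_q(n,5)\leq q^n/\binom n2$.

  For the lower bound, let $M=q$, $N=n$ and $B=\{\beta_1,\ldots,\beta_n\}$. Classify the
  words $x\in\{0,\ldots,q-1\}^n$ by $\sum_ix_i\bmod4q$ and $\sum_ix_i\pi(\beta_i)$. If two
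  words in one class differ in at most four positions, then the differences in these
  positions add up to zero as integers. Lemma~\ref{lem:parabola} then shows that they all
  vanish. So each class is a code of distance at least five, and the largest class has at
  least $q^n/(4q|F|^2)=\Omega(q^nn^{-2-2\eta})$ words.
\end{proof}

\section{Proof of Lemma~\ref{lem:words}}\label{sec:words}

We recall the statement.

\begin{lemma*}
  For every $k\geq1$ there exist a finite set $\cD$ of positive integers and a positive
  integer $C$ such that the following holds for every $h\geq2$. There is a map $\varphi$
  from the words of length at most $k$ over $\{0,\ldots,h\}$ to $\{0,\ldots,h^C\}$ with
  these properties.
  \begin{enumerate}[label=(\roman*)]
  \item If $w'$ is obtained from $w$ by inserting one letter, then
    $\varphi(w')-\varphi(w)$ is a $\cD$-square.
  \item If $w'\neq w''$ are both obtained from $w$ by inserting one letter, then
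    $\varphi(w')\neq\varphi(w'')$.
  \end{enumerate}
\end{lemma*}

\begin{proof}
  We attach to each word a quadratic form, in such a way that inserting a letter adds a
  multiple of a square. We then evaluate the forms at a suitable integer point.

  Let $\Lambda=5k^3$. For a word $w=a_1\cdots a_\ell$ with $\ell\leq k$, let $G_w$ be the
  symmetric $\ell\times\ell$ matrix with zero diagonal whose $(i,j)$ entry, for $i<j$, is
  $1$ if $a_i<a_j$ and $0$ otherwise. Its operator norm is at most $k$. Hence
  $A_w=\Lambda I+G_w$ is positive definite, and $d_w=\det A_w$ is a positive integer not
  exceeding $(\Lambda+k)^k$. Introduce variables $X_0,\ldots,X_h$, and put
  \begin{align*}
    V_w & = (X_{a_1},\ldots,X_{a_\ell})^\top; & Q_w & = V_w^\top A_w^{-1}V_w.
  \end{align*}
  For the empty word we take $d_w=1$ and $Q_w=0$.

  Suppose that $w'$ is obtained from $w$ by inserting the letter $a$. After moving the new
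  index to the last position, we have
  \begin{align*}
    A_{w'} & = \begin{pmatrix}A_w&g\\ g^\top&\Lambda\end{pmatrix}; &
    V_{w'} & = \begin{pmatrix}V_w\\ X_a\end{pmatrix},
  \end{align*}
  for some $0/1$ vector $g$. The Schur complement $\Lambda-g^\top A_w^{-1}g$ equals
  $d_{w'}/d_w$. The formula for the inverse of a block matrix therefore gives
  \begin{align}\label{eq:schur}
    Q_{w'}-Q_w & = \frac{\big(X_a-g^\top A_w^{-1}V_w\big)^2}{\Lambda-g^\top A_w^{-1}g}
    = \frac{\big(d_wX_a-g^\top\adj(A_w)V_w\big)^2}{d_wd_{w'}}.
  \end{align}
  The last numerator is the square of a linear form with integer coefficients.

  Next we show that the relevant forms are distinct. Let $n_a(w)$ be the number of
  occurrences of $a$ in $w$. For $a\neq b$, let $n_{ab}(w)$ be the number of pairs $i<j$
  with $a_i=a$ and $a_j=b$. The Neumann series gives
  \begin{align*}
    A_w^{-1} & = \Lambda^{-1}I-\Lambda^{-2}G_w+R_w,\qquad\text{where }
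    \|R_w\|\leq2k^2\Lambda^{-3}.
  \end{align*}
  For $0/1$ vectors $y,z$ we have $|y^\top R_wz|\leq2k^3\Lambda^{-3}=\frac25\Lambda^{-2}$.
  So the coefficient of $X_a^2$ in $Q_w$ is within $\frac25\Lambda^{-2}$ of
  $\Lambda^{-1}n_a(w)$. Similarly, for $a<b$, the coefficient of $X_aX_b$ is within
  $\frac45\Lambda^{-2}$ of $-2\Lambda^{-2}n_{ab}(w)$. Thus $Q_w$ determines all the numbers
  $n_a(w)$, and all $n_{ab}(w)$ with $a<b$. Since $n_{ab}+n_{ba}=n_an_b$, it determines the
  remaining $n_{ab}(w)$ as well.

  In particular, $Q_{w'}\neq Q_w$ if $w'$ is obtained from $w$ by inserting a letter. Now
  let $w'\neq w''$ both be obtained in this way. If the inserted letters differ, then some
  $n_a$ differs. If the same letter $a$ is inserted, then some letter $b\neq a$ of $w$ lies
  between the two places of insertion, and $n_{ab}(w')\neq n_{ab}(w'')$. In both cases
  $Q_{w'}\neq Q_{w''}$.

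  There are at most $(h+2)^k$ words. So the product of the non-zero polynomials
  $Q_w-Q_{w'}$, over all pairs of words, has degree less than $T=3(h+2)^{2k}$. Hence it is
  non-zero at some point $x\in[T]^{h+1}$. Let $\Pi=\big((\Lambda+k)^k\big)!$, which is
  divisible by every $d_w$, and define
  \begin{align*}
    \varphi(w) & = \Pi^2\,Q_w(x); & \cD & = [\Pi^2].
  \end{align*}
  Then $\varphi(w)$ is a non-negative integer. Since $\|A_w^{-1}\|\leq1$, it is at most
  $\Pi^2kT^2$, which is at most $h^C$ for a suitable $C=C(k)$. Item~(ii) holds by the
  choice of $x$. Finally, by~\eqref{eq:schur}, the difference $\varphi(w')-\varphi(w)$
  in~(i) is $\Pi^2/(d_wd_{w'})\in\cD$ times the square of an integer, and it is non-zero by
  the choice of $x$.
\end{proof}

\section{Proof of Lemma~\ref{lem:parabola}}\label{sec:parabola}

We recall the statement.

\begin{lemma*}
  For every finite set $\cD$ of positive integers and every $\eta>0$ there exists $C$ such
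  that the following holds for all positive integers $N$ and $M$. There are a finite field
  $F$ of characteristic greater than $2M$, with $|F|\leq CM^CN^{1+\eta}$, and a set
  $B\subset F$ of size $N$ with this property. Suppose that $c_1,\ldots,c_4$ are integers,
  that each $|c_j|$ is zero or a $\cD$-square not exceeding $M$, and that
  $b_1,\ldots,b_4\in B$. If
  \begin{align*}
    \sum_jc_j=0\ \text{ in }\mathbb{Z}\qquad\text{and}\qquad
    \sum_jc_jb_j=\sum_jc_jb_j^2=0\ \text{ in }F,
  \end{align*}
  then $\sum_{j:\,b_j=b}c_j=0$ for every $b\in B$.
\end{lemma*}

The idea of combining a parabola with Behrend's sphere~\cite{Beh} is due to
Ruzsa~\cite{Ruz}. The linear and the quadratic equation together put the $b_j$ on a line,
in ratios that involve $\sqrt{c_1c_2c_3c_4}$. To treat irrational ratios, and many of them
at once, we take the sphere over a real number field.

We use one consequence of Landau's prime ideal theorem~\cite{Lan}. For every number field
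there is a constant $C_0$ such that, for every $X\geq1$, its ring of integers has a prime
ideal whose norm lies in $(X,C_0X]$.

\begin{proof}
  Let $\mathbb{K}\subset\mathbb{R}$ be the field generated by the square roots of the
  elements of $\cD$. Let $g$ be its degree, $\cO$ its ring of integers, and
  $\theta_1,\ldots,\theta_g$ an integral basis. For $\xi\in\cO$, write $\|\xi\|$ for the
  largest absolute value of a conjugate of $\xi$. Fix $m\geq3$ with $m/(m-2)\leq1+\eta$.
  The constants $C_1,C_2\geq1$ below depend only on these choices.

  We first construct $F$ and $B$. For a positive integer $L$, let
  \begin{align*}
    \mathcal{X} & = \Big\{\sum_{i=1}^gt_i\theta_i:t_1,\ldots,t_g\in\{0,\ldots,L-1\}\Big\}.
  \end{align*}
  Then $|\mathcal{X}|=L^g$, and $\|\xi\|\leq C_1L$ for $\xi\in\mathcal{X}$. For
  $(\xi_1,\ldots,\xi_m)\in\mathcal{X}^m$, the coordinates of $\xi_1^2+\cdots+\xi_m^2$ in
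  the integral basis are $O(L^2)$. So this sum takes at most $C_2L^{2g}$ values. We choose
  $L=\lceil(C_2N)^{1/(g(m-2))}\rceil$. By the pigeonhole principle, there is a set
  $\mathcal{S}\subset\mathcal{X}^m$ of $N$ points that lie on one sphere in $\mathbb{R}^m$.

  Let $Z=16C_1M^2L$, and let $\fp$ be a prime ideal of $\cO$ whose norm lies in
  $(Z^g,C_0Z^g]$. The norm of a non-zero element of $\fp$ is divisible by the norm of
  $\fp$. Therefore
  \begin{align}\label{eq:small}
    \xi\in\fp\ \text{ and }\ \|\xi\|\leq Z\quad\Longrightarrow\quad\xi=0.
  \end{align}
  Let $F$ be the extension of degree $m$ of the field $\cO/\fp$, identified with
  $(\cO/\fp)^m$ as a vector space. By~\eqref{eq:small}, its characteristic exceeds
  $Z>2M$. Moreover,
  \begin{align*}
    |F| & \leq(C_0Z^g)^m\leq CM^CN^{m/(m-2)}\leq CM^CN^{1+\eta}
  \end{align*}
  for a suitable $C$. Let $B\subset F$ be the reduction of $\mathcal{S}$ modulo $\fp$.
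  By~\eqref{eq:small}, reduction is injective on $\mathcal{S}$, so $|B|=N$.

  Now let $c_j$ and $b_j$ be as in the statement, and let $x_j\in\mathcal{S}$ be the point
  that reduces to $b_j$. Applying~\eqref{eq:small} in each coordinate, we see that if
  $\gamma_1,\ldots,\gamma_4\in\cO$ satisfy $\|\gamma_j\|\leq4M^2$, then
  \begin{align}\label{eq:lift}
    \sum_j\gamma_jb_j=0\ \text{ in }F\quad\Longrightarrow\quad
    \sum_j\gamma_jx_j=0\ \text{ in }\mathbb{R}^m.
  \end{align}

  We may assume that not all $c_j$ are zero. Suppose first that one of the two signs occurs
  only once among them. After permuting the indices and changing all signs if necessary, we
  have $c_4<0$ and $c_1,c_2,c_3\geq0$. By~\eqref{eq:lift}, the point $x_4$ is a convex
  combination, with positive weights, of the points $x_j$ with $c_j>0$. All these points
  lie on one sphere, so they coincide, and the conclusion follows.

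  Otherwise we may assume that
  $(c_1,\ldots,c_4)=(\Delta_1,\Delta_2,-\Delta_3,-\Delta_4)$ with every $\Delta_j$
  positive. Put $\sigma=\Delta_1+\Delta_2=\Delta_3+\Delta_4$ and
  $\delta_j=\sqrt{\Delta_j}$. Since $\Delta_j$ is a $\cD$-square, we have
  $\delta_j\in\cO$ and $\|\delta_j\|\leq\sqrt M$. The elements $\sigma$ and $\Delta_j$ are
  non-zero in $F$. We have the identity
  \begin{align*}
    \sigma(\Delta_1b_1^2+\Delta_2b_2^2)-(\Delta_1b_1+\Delta_2b_2)^2
    & = \Delta_1\Delta_2(b_2-b_1)^2,
  \end{align*}
  and its analogue for the indices $3$ and $4$. By hypothesis, the two left-hand sides are
  equal. Taking square roots in $F$, we get
  \begin{align}\label{eq:root}
    \delta_3\delta_4(b_3-b_4) & = \pm\,\delta_1\delta_2(b_2-b_1).
  \end{align}
  The linear equation can be written as
  \begin{align}\label{eq:linear}
    \sigma(b_3-b_1) & = \Delta_2(b_2-b_1)+\Delta_4(b_3-b_4).
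  \end{align}

  If $b_1=b_2$, then~\eqref{eq:root} and~\eqref{eq:linear} show that all four $b_j$ are
  equal, and we are done. So let $b_1\neq b_2$. Then $b_3\neq b_4$ by~\eqref{eq:root}.
  Multiplying~\eqref{eq:linear} by $\delta_3$ and using~\eqref{eq:root}, we obtain
  \begin{align*}
    \delta_3\sigma\,(b_3-b_1)
    & = (\delta_3\Delta_2\pm\delta_1\delta_2\delta_4)(b_2-b_1).
  \end{align*}
  Both coefficients lie in $\cO$ and satisfy $\|\cdot\|\leq2M^{3/2}$. By~\eqref{eq:lift},
  the same relation holds for $x_1,x_2,x_3$ in $\mathbb{R}^m$. As $\delta_3\sigma\neq0$,
  the point $x_3$ lies on the line through $x_1$ and $x_2$. A line meets a sphere in at
  most two points, so $b_3\in\{b_1,b_2\}$. By symmetry, $b_4\in\{b_1,b_2\}$.

  We may therefore assume that $b_3=b_1$ and $b_4=b_2$. The linear equation becomes
  $(\Delta_1-\Delta_3)(b_1-b_2)=0$. Since the characteristic exceeds $2M$, we conclude that
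  $\Delta_1=\Delta_3$ and $\Delta_2=\Delta_4$, as required.
\end{proof}

\end{document}
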